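# The PROP of Hopf algebras: normal forms, a Magnus theorem, and pure virtual braids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pirashvili described the PROP of bialgebras explicitly and left the PROP of Hopf algebras to later work. We describe that PROP, with a unique normal form for every morphism. We do the same when the antipode is invertible or satisfies $S^{2d}=\mathrm{id}$. The normal forms are linearly independent over every field. For an arbitrary or invertible antipode, they are already independent on a single connected graded Hopf algebra. As an application, all pure virtual braid groups are residually torsion-free nilpotent, which answers a question of Bardakov and Bellingeri.

## 1. Introduction

### Previous results

Pirashvili [P, Theorem 5.2] identified the PROP of bialgebras with the category $\mathcal{QF}(\mathsf{as})$ of spans of finite sets with ordered fibres. Lack [L] recovered this description through distributive laws. Becerra [Be] gave another model and a unique normal form.

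For commutative Hopf algebras the PROP is the category of finitely generated free groups, and the cocommutative case is dual (see [P] and Habiro [H]). For general Hopf algebras, Pirashvili announced an explicit description [P, §5, Remark 1]. To my knowledge none has appeared, and recent work on Hopf algebra identities [GM] uses the presentation by generators and relations.

Several related results are known. It is folklore that every Hopf operation can be expanded in Sweedler notation. The cancellation move below is, in the involutory case, Kuperberg's two-point move on Heegaard diagrams [K]. Takeuchi [T] constructed free Hopf algebras on coalgebras, and Nichols [N] gave bases for them. Grinberg [G] proved composition formulas and linear independence for unary operations of fixed degree on connected graded bialgebras.

Bardakov and Bellingeri [BB] asked whether the pure virtual braid groups $vP_n$, and their upper triangular subgroups $vP_n^+$, are residually torsion-free nilpotent. This is known for $n\le3$ [BMVW]. The case $n\geq4$ is recorded as open in [SW], and I know of no later solution.

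### Diagrams

Let $\mathsf H_{\mathbb N}$ be the PROP generated by $\mu,\eta,\Delta,\varepsilon,S$ subject to the Hopf algebra axioms. Let $\mathsf H_{\mathbb Z}$ be obtained by adjoining $S^{-1}$. For $d\ge1$, let $\mathsf H_{\mathbb Z/2d}$ be obtained by imposing $S^{2d}=\mathrm{id}$. Throughout, $\Lambda$ is one of $\mathbb N,\mathbb Z,\mathbb Z/2d$. In each case $S^k$ and the parity of $k$ make sense for $k\in\Lambda$.

A **$\Lambda$-diagram** $D:m\to n$ is a finite set of *edges* with:

- a partition into $m$ numbered, totally ordered *rows*;
- a partition into $n$ numbered, totally ordered *columns*;
- a label $\ell(u)\in\Lambda$ for each edge $u$.

Rows and columns may be empty. Diagrams are taken up to isomorphism, and $|D|$ is the number of edges. If the rows have sizes $p_i$ and the columns have sizes $q_j$, put
$$[D]=(\mu^{q_1}\otimes\cdots\otimes\mu^{q_n})\circ\pi\circ\Big(\bigotimes_u S^{\ell(u)}\Big)\circ(\Delta^{p_1}\otimes\cdots\otimes\Delta^{p_m})\in\mathsf H_\Lambda(m,n).$$
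Here $\Delta^p:1\to p$ and $\mu^q:q\to1$ are the iterated operations, with $\Delta^0=\varepsilon$ and $\mu^0=\eta$. The permutation $\pi$ takes the edges from row order to column order.

A pair of edges $u,v$ is **cancellable** if $u$ immediately precedes $v$ in a row and there is $k\in\Lambda$ with $\{\ell(u),\ell(v)\}=\{k,k+1\}$ such that either

- $k$ is even and $u$ immediately precedes $v$ in a column, or
- $k$ is odd and $v$ immediately precedes $u$ in a column.

A diagram with no cancellable pair is **reduced**. For example, over $\mathbb Z$ the diagrams of $x_{(1)}S(x_{(2)})$ and $S^2(x_{(2)})S(x_{(1)})$ are cancellable pairs. Those of $S(x_{(2)})x_{(1)}$ and $x_{(1)}S^3(x_{(2)})$ are reduced.

The tensor product of diagrams is juxtaposition. For $D:m\to n$ and $E:n\to r$, the **composite** $E\circ D$ is defined as follows.

- Its edges are the pairs $(u,v)$ with $u$ in column $j$ of $D$ and $v$ in row $j$ of $E$, for some $j$.
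- The edge $(u,v)$ has the row number of $u$, the column number of $v$, and label $\ell(u)+\ell(v)$.
- Rows are ordered first by $u$, in the row order of $D$. Ties are broken by the row order of $E$, reversed if $\ell(u)$ is odd.
- Columns are ordered first by $v$, in the column order of $E$. Ties are broken by the column order of $D$, reversed if $\ell(v)$ is odd.

### New results

**Theorem A.** *Deleting cancellable pairs from a $\Lambda$-diagram, in any order, ends in a unique reduced diagram. The map $D\mapsto[D]$ is a bijection from reduced $\Lambda$-diagrams $m\to n$ onto $\mathsf H_\Lambda(m,n)$. Under this bijection, the tensor product is juxtaposition, and composition is $E\circ D$ followed by reduction.*

The diagrams with all labels zero are reduced, and they form exactly $\mathcal{QF}(\mathsf{as})$. So Theorem A extends Pirashvili's description. It also shows that the functors $\mathcal{QF}(\mathsf{as})\to\mathsf H_{\mathbb N}\to\mathsf H_{\mathbb Z}$ are faithful, and it solves the word problem in each $\mathsf H_\Lambda$.

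Let $K$ be any field. Let $U=K\langle x_{ij}:0\le i<j\rangle$ be the connected graded Hopf algebra with $\deg x_{ij}=j-i$ and $\Delta x_{ij}=\sum_{i\le r\le j}x_{ir}\otimes x_{rj}$, where $x_{ii}=1$.

**Theorem B.**

1. *For each $\Lambda$ there is an $\mathsf H_\Lambda$-algebra over $K$ on which, for all $m,n$, the operations of the reduced $\Lambda$-diagrams $m\to n$ are linearly independent.*
2. *For $\Lambda=\mathbb N$ or $\mathbb Z$, the connected graded Hopf algebra $U$ has this property.*

Thus a $K$-linear identity in $\mu,\eta,\Delta,\varepsilon,S^{\pm1}$ that holds in all connected graded Hopf algebras follows formally from the axioms. This is an analogue of the Magnus embedding of free groups.

**Theorem C.** *For every $n$, the pure virtual braid group $vP_n$ is residually torsion-free nilpotent, and residually a finite $p$-group for every prime $p$.*

The proofs of Theorems A and B use only standard facts. Theorem C also uses a theorem of Chterental, stated in §5.

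## 2. Existence of normal forms

**Lemma 1.**

1. *$[D\otimes E]=[D]\otimes[E]$ and $[E\circ D]=[E]\circ[D]$.*
2. *Deleting a cancellable pair does not change $[D]$.*
3. *Every morphism of $\mathsf H_\Lambda$ equals $[D]$ for some reduced $D$.*

*Proof.* (1) The first formula is clear. For the second, consider column $j$ of $D$, of size $q$, and row $j$ of $E$, of size $p$. The bialgebra axioms give
$$\Delta^p\mu^q=(\mu^q)^{\otimes p}\circ\tau\circ(\Delta^p)^{\otimes q},$$
where $\tau$ transposes a $q\times p$ array. This produces one wire for each pair $(u,v)$.

The antipode reverses products and coproducts, and preserves the unit and counit. Hence $S^{\ell(u)}$ moves through $\Delta^p$, reversing its outputs exactly when $\ell(u)$ is odd. Likewise $S^{\ell(v)}$ moves through $\mu^q$, reversing its inputs exactly when $\ell(v)$ is odd. Merging the iterated products and coproducts gives $[E\circ D]$.

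(2) By associativity and coassociativity, the pair can be replaced by a single wire carrying
$$S^k\circ\mu\circ\big(S^{\ell(u)-k}\otimes S^{\ell(v)-k}\big)\circ\Delta=S^k\eta\varepsilon=\eta\varepsilon .$$
Here the exponents inside the bracket are $0$ and $1$, in some order, and $S^k$ reverses the product exactly when $k$ is odd. A wire carrying $\eta\varepsilon$ can be erased by the unit and counit axioms.

(3) The generators and permutations have the form $[D]$. Apply (1), and then (2) as long as possible. ∎

## 3. Linear independence

### The test algebras

Let
$$A=K\langle g_i^{\pm1}\ (i\geq0),\ x_{ij}\ (0\le i<j)\rangle$$
be the free product of the group algebra of a free group with a free algebra. Put $x_{ii}=g_i$. Make $A$ a bialgebra by
$$\Delta x_{ij}=\sum_{i\le r\le j}x_{ir}\otimes x_{rj},\qquad \varepsilon(x_{ij})=\delta_{ij}.$$
Define an algebra antihomomorphism $S$ by $S(g_i)=g_i^{-1}$ and
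$$S(x_{ij})=\sum_{i=i_0<\dots<i_r=j}(-1)^r g_{i_0}^{-1}x_{i_0i_1}g_{i_1}^{-1}\cdots x_{i_{r-1}i_r}g_{i_r}^{-1}.\tag{1}$$
These are the entries of the inverse of the triangular matrix $(x_{ij})$. So the antipode axioms hold on generators, and hence on $A$. Reversing every word in (1) gives an antipode for $A^{\mathrm{op}}$. Therefore $S$ is bijective, and $S^{-1}$ is given by the reversed formula.

This $A$ is Takeuchi's free Hopf algebra on the triangular matrix coalgebra. Setting all $g_i=1$ gives $U$.

Fix $d\ge0$, and read $\mathbb Z/0$ as $\mathbb Z$. Put $t_i=g_ig_{i-1}^{-1}$ for $i\geq1$. Let $\Gamma$ be the *abelian* group generated by the $g_i$ subject to $t_i^d=1$. For each fixed $i$,
$$\Gamma=\langle g_i\rangle\oplus\bigoplus_{j\ge1}\langle t_j\rangle\cong\mathbb Z\oplus\bigoplus_{j\geq1}\mathbb Z/d.\tag{2}$$
Let $B_d$ be the Hopf algebra obtained from $A$ by imposing the relations of $\Gamma$. Its antipode is bijective. It has a basis of *words*
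$$\gamma_0z_1\gamma_1\cdots z_r\gamma_r,$$
where $\gamma_s\in\Gamma$ and each $z_s$ is a *letter* $x_{ij}$ with $i<j$. Call the letters $y_i=x_{i-1,i}$ *short* and all other letters *long*.

Formula (1) gives $S(y_i)=-g_{i-1}^{-1}y_ig_i^{-1}$ and $S^2(y_i)=t_iy_it_i^{-1}$. Hence, for $a\in\mathbb Z$ and $\alpha\in\{0,1\}$,
$$S^{2a+\alpha}(y_i)=(-1)^\alpha\,t_i^{a}g_{i-1}^{-\alpha}\;y_i\;g_i^{-\alpha}t_i^{-a},\tag{3}$$
$$S^{2a-\alpha}(y_i)=(-1)^\alpha\,t_i^{a}g_{i}^{-\alpha}\;y_i\;g_{i-1}^{-\alpha}t_i^{-a}.\tag{4}$$

By (1), the antipode of a long letter contains products of short letters. The following ideal collects all such unwanted terms. Let $\mathfrak a\subset B_d$ be the two-sided ideal generated by the long letters and by all $S^k(y_ig_i^{-1}y_{i+1})$ with $k\in\mathbb Z$.

Up to sign and outer factors from $\Gamma$, the latter generators for $k=2c$ and $k=2c-1$ are, respectively,
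$$y_i\,\big(t_i^{-c}g_i^{-1}t_{i+1}^{c}\big)\,y_{i+1}\qquad\text{and}\qquad y_{i+1}\,\big(t_{i+1}^{-c}g_i^{-1}t_i^{c}\big)\,y_i.\tag{5}$$
So $\mathfrak a$ is spanned by the words that contain a long letter or a subword (5). Call all other words *clean*. They form a basis of $B_d/\mathfrak a$.

**Lemma 2.** *If $x$ is a long letter, then $S^k(x)\in\mathfrak a$ for all $k\in\mathbb Z$.*

*Proof.* By (1) and its reverse, each term of $S^{\pm1}(x)$ contains either a long letter or a subword (5) with $c=0$. The other generators of $\mathfrak a$ are permuted by $S^{\pm1}$. Thus $S^{\pm1}(\mathfrak a)\subseteq\mathfrak a$. ∎

The map $S^{2d}$ is a Hopf algebra automorphism of $B_d$. Hence the image of $S^{2d}-\mathrm{id}$ generates a Hopf ideal $\mathfrak b$. Put $A_d=B_d/\mathfrak b$. This is an $\mathsf H_{\mathbb Z/2d}$-algebra, and $A_0=B_0$.

The ideal $\mathfrak b$ is generated by the elements $S^{2d}(z)-z$, where $z$ runs over the algebra generators. These vanish for elements of $\Gamma$, and for short letters by (3). For long letters they lie in $\mathfrak a$. So $\mathfrak b\subseteq\mathfrak a$, and *the coefficient of a clean word is a well-defined linear form on $A_d$*. We may therefore compute such coefficients in $B_d$, using any integer lifts of the labels.

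### A coefficient that detects a diagram

Given row sizes $p=(p_1,\dots,p_m)$, put $e_1=0$ and $e_{i+1}=e_i+p_i+1$, and set
$$\xi_p=x_{e_1,e_1+p_1}\otimes\cdots\otimes x_{e_m,e_m+p_m}.$$
Let $D$ be a $\mathbb Z/2d$-diagram with these row sizes. Give the $r$-th edge $u$ of row $i$ the letter $y(u)=y_{e_i+r}$. Two edges receive letters with consecutive indices only if they are consecutive in one row.

By (3), there is a tensor product of words $w(D)$ such that
$$\bigotimes_{j=1}^n\ \prod_{u\in\text{column }j}S^{\ell(u)}\big(y(u)\big)=\pm w(D),$$
where each product is taken in column order.

**Lemma 3.** *For fixed $p$, the tensor $w(D)$ determines $D$. If $D$ is reduced, every word in $w(D)$ is clean.*

*Proof.* The letters determine the columns and their orders. The labels in a column can then be read from left to right. By (2), the factor $t_i^ag_{i-1}^{-\alpha}$ in front of the first letter determines $\alpha$ and $a\bmod d$, and hence the first label. This label determines the right-hand factor in (3). Dividing by that factor exposes the left-hand factor of the second letter, and so on.

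Now let $D$ be reduced. No long letter occurs in $w(D)$, so it remains to exclude the subwords (5).

Suppose $y_i$ is followed by $y_{i+1}$ in a column. Write their labels as $2a+\alpha$ and $2b+\beta$, with $\alpha,\beta\in\{0,1\}$. By (3), the group element between them is
$$t_i^{-a}g_i^{-\alpha-\beta}t_{i+1}^b.$$
By (2), this gives the first word in (5) only if $\alpha+\beta=1$ and $a\equiv b\equiv c\pmod d$. The labels are then $\{2c,2c+1\}$, and the pair is cancellable.

Suppose instead that $y_{i+1}$ is followed by $y_i$. Write their labels as $2b-\beta$ and $2a-\alpha$. By (4), the group element between them is
$$t_{i+1}^{-b}g_i^{-\alpha-\beta}t_i^a.$$
This gives the second word in (5) only if the labels are $\{2c-1,2c\}$. Again the pair is cancellable. Both cases are impossible in a reduced diagram. ∎

**Lemma 4.** *Let $D:m\to n$ be reduced with row sizes $p$. Let $E:m\to n$ be any diagram with $|E|\le|D|$. The coefficient of $w(D)$ in $[E](\xi_p)$ is $\pm1$ if $E=D$, and is $0$ otherwise.*

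*Proof.* Expand the iterated coproducts in $[E](\xi_p)$. Each term cuts every interval $[e_i,e_i+p_i]$ into consecutive pieces, possibly of length zero, one for each edge in row $i$ of $E$. An empty row contributes zero unless $p_i=0$.

If some piece has length at least two, Lemma 2 puts one output factor in $\mathfrak a$. Since the words of $w(D)$ are clean, such a term does not contribute.

In a contributing term, therefore, all pieces have length at most one. So row $i$ of $E$ has at least $p_i$ edges. Since $|E|\le\sum p_i$, the row sizes of $E$ are exactly $p$, and all pieces have length one. There is just one such term, namely $\pm w(E)$. Lemma 3 finishes the proof. ∎

*Proof of Theorem B(1).* Take a nontrivial linear combination of reduced $\mathbb Z/2d$-diagrams, where $d\geq0$. Among the diagrams with nonzero coefficient, choose $D$ with $|D|$ maximal. Evaluate the combination on $\xi_p\in A_d^{\otimes m}$, where $p$ gives the row sizes of $D$. By Lemma 4, the coefficient of $w(D)$ is nonzero.

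The case $\Lambda=\mathbb N$ follows from $d=0$, since a reduced $\mathbb N$-diagram is also a reduced $\mathbb Z$-diagram. ∎

*Proof of Theorem A.* Lemma 1 gives surjectivity and the formulas for composition and tensor product. Theorem B(1) gives injectivity. Two reduced diagrams obtained from the same diagram represent the same morphism by Lemma 1(2), so they are equal. ∎

## 4. The Magnus theorem

For a Hopf algebra $H$, let $I=\ker\varepsilon$, and let $I_n$ be the augmentation ideal of $H^{\otimes n}$. Put $J=\mathrm{id}-\eta\varepsilon$.

Call a diagram *plain* if all its labels are zero. For a plain diagram $E$, let $\langle E\rangle$ be the operation obtained from $[E]$ by placing $J$ on every edge. It takes values in $I_n^{|E|}$.

**Lemma 5.** *Let $\Phi$ be a $K$-linear combination of $\mathbb Z$-diagrams $m\to n$, and let $r\ge1$. There are scalars $c_E$, indexed by the plain diagrams with $|E|<r$, such that*
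$$\Phi-\sum_Ec_E\langle E\rangle$$
*takes values in $I_n^r$ on every Hopf algebra with bijective antipode.*

*Proof.* Write $*$ for convolution and put $P_+=\sum_{j<r}(-J)^{*j}$. Then $\mathrm{id}*P_+=\eta\varepsilon-(-J)^{*r}$. Hence
$$S-P_+=S*(-J)^{*r},$$
which takes values in $I^r$. The same construction with the opposite multiplication gives an operation $P_-$ such that $S^{-1}-P_-$ takes values in $I^r$.

For composition powers we have
$$S^{\pm k}-P_\pm^k=\sum_{a=0}^{k-1}S^{\pm a}\,(S^{\pm1}-P_\pm)\,P_\pm^{k-1-a}.$$
This also takes values in $I^r$, because $S^{\pm1}$ preserves $I^r$.

Replace $S^{\pm k}$ by $P_\pm^k$ on every edge in $\Phi$. This changes $\Phi$ by a map into $I_n^r$. The result is a linear combination of bialgebra operations that does not depend on $H$. By Lemma 1(1), it is a linear combination of plain diagrams.

Finally, substitute $\mathrm{id}=J+\eta\varepsilon$ on each edge, erase the edges carrying $\eta\varepsilon$, and discard the terms $\langle E\rangle$ with $|E|\ge r$. ∎

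**Lemma 6.** *In $A^{\otimes n}$ we have $\bigcap_r I_n^r=0$.*

*Proof.* The algebra $A$ is the monoid algebra of the free product of the free group on the $g_i$ with the free monoid on the elements $1+x_{ij}$, $i<j$. So $A^{\otimes n}$ embeds, as an augmented algebra, in a group algebra $KG$, where $G$ is a product of $n$ free groups.

It is classical that the powers of the augmentation ideal $\mathfrak m$ of $KG$ intersect in zero. We recall the argument. Consider the functions $G\to K$ whose linear extensions vanish on some power of $\mathfrak m$. They form a unital algebra under pointwise multiplication, because the coproduct of $KG$ maps $\mathfrak m^{r+s}$ into $\mathfrak m^r\otimes KG+KG\otimes\mathfrak m^s$. They separate points, by the Magnus embedding of a free group in noncommutative power series over $K$, which is valid in every characteristic. Hence they take arbitrary prescribed values on any finite subset of $G$. So every nonzero element of $KG$ lies outside some $\mathfrak m^r$. ∎

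*Proof of Theorem B(2).* Suppose that a linear combination $\Phi$ of reduced $\mathbb Z$-diagrams vanishes on $U$. Fix $r$ and take the scalars $c_E$ of Lemma 5. On $U$, the operation $\sum c_E\langle E\rangle$ takes values in $I_n^r$. This ideal is spanned by the tensors of words having at least $r$ letters in total.

Let $D$ be plain, with $|D|<r$ and row sizes $p$. In $U$ we have $J(x_{ii})=0$, and $J(x_{ij})=x_{ij}$ for $i<j$. So $\langle E\rangle(\xi_p)$ is a sum over cuttings of the intervals into pieces of positive length. The tensor $w(D)$ has only short letters, so it can arise only when all pieces have length one. Its coefficient in $\langle E\rangle(\xi_p)$ is therefore $1$ if $E=D$, and $0$ otherwise. Since $w(D)$ has fewer than $r$ letters, $c_D=0$.

Thus all the $c_E$ vanish. Applying Lemma 5 to $A$ shows that $\Phi(A^{\otimes m})\subseteq I_n^r$. This holds for every $r$, so $\Phi$ vanishes on $A$ by Lemma 6. It then vanishes on the quotient $A_0$. By §3, all coefficients of $\Phi$ are zero. ∎

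## 5. Pure virtual braids

The group $vP_n$ has generators $\sigma_{ij}$, for $1\le i\ne j\le n$, and relations
$$\sigma_{ij}\sigma_{ik}\sigma_{jk}=\sigma_{jk}\sigma_{ik}\sigma_{ij},\qquad \sigma_{ij}\sigma_{kl}=\sigma_{kl}\sigma_{ij},$$
where distinct letters denote distinct indices. We construct unipotent representations of $vP_n$ and use Theorem B(2) to show that they separate its elements.

### Unipotent representations

Let $H$ be a Hopf algebra with bijective antipode. We use a standard Yetter–Drinfeld module. Give $V=H\otimes H$ the right action and left coaction
$$(b\otimes a)h=b\otimes ah,\qquad \delta(b\otimes a)=S^{-1}(a_{(3)})\,b_{(1)}a_{(1)}\otimes(b_{(2)}\otimes a_{(2)}).$$
Write $\delta(v)=v_{(-1)}\otimes v_{(0)}$. The definitions give
$$\delta(vh)=S^{-1}(h_{(3)})\,v_{(-1)}h_{(1)}\otimes v_{(0)}h_{(2)}.\tag{6}$$

The operator $R(v\otimes w)=v_{(0)}\otimes wv_{(-1)}$ has inverse $v\otimes w\mapsto v_{(0)}\otimes wS(v_{(-1)})$. Let $R_{ij}$ denote $R$ acting on factors $i,j$ of $V^{\otimes n}$.

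Apply $R_{12},R_{13},R_{23}$ to $u\otimes v\otimes w$, either in this order or in the reverse order. By (6) and the identity $h_{(2)}S^{-1}(h_{(1)})=\varepsilon(h)1$, both results equal
$$u_{(0)}\otimes v_{(0)}u_{(-1)}\otimes w\,v_{(-1)}u_{(-2)}.$$
Hence $\sigma_{ij}\mapsto R_{ij}$ defines a right action of $vP_n$ on $V^{\otimes n}$.

Let $U_N\subset U$ be the Hopf subalgebra generated by the $x_{ij}$ with $j\le N$. It has bijective antipode and finite-dimensional graded pieces, and $U=\bigcup_N U_N$. For $H=U_N$, the action preserves each homogeneous component of $V^{\otimes n}$, and these components are finite-dimensional.

**Lemma 7.** *For $H=U_N$, the group $vP_n$ acts on each homogeneous component of $V^{\otimes n}$ by unitriangular matrices in a suitable basis.*

*Proof.* Filter $H$ by the powers $I^r$, filter $V$ by $V^r=H\otimes I^r$, and give tensor products the total filtration. We claim that
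$$v\in V^r\quad\Longrightarrow\quad \delta(v)-1\otimes v\ \text{ has filtration at least } r+1.\tag{7}$$
For $r=0$ this follows from the counit axiom.

The space $V^{r+1}$ is spanned by the elements $vh$ with $v\in V^r$ and $h\in I$. For $h\in I$ we have $S^{-1}(h)\equiv-h\pmod{I^2}$ and
$$h_{(1)}\otimes h_{(2)}\otimes h_{(3)}\equiv h\otimes1\otimes1+1\otimes h\otimes1+1\otimes1\otimes h\pmod{I_3^2}.$$
By (6) and induction, modulo filtration $r+2$,
$$\delta(vh)\equiv h\otimes v+1\otimes vh-h\otimes v=1\otimes vh.$$
This proves (7).

Since $V^rI^s\subseteq V^{r+s}$, it follows that each $R_{ij}-\mathrm{id}$ strictly raises the filtration. On a homogeneous component the filtration is finite. Choose a basis adapted to it. ∎

### Chterental's theorem

A *Gauss diagram* consists of $n$ numbered oriented intervals, called *lines*, and finitely many signed arrows with distinct endpoints on the lines. An arrow records a crossing and points from the overpass to the underpass. A word in the $\sigma_{ij}^{\pm1}$ gives a Gauss diagram, with one arrow of sign $\pm$ from line $i$ to line $j$ for each successive letter.

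A Gauss diagram is *acyclic* if its arrows and line segments form no directed cycle. Diagrams of words are acyclic. A Gauss diagram is *OU* (over-then-under) if on every line all tails precede all heads. An *R2 deletion* removes two arrows of opposite signs whose tails are adjacent and whose heads are adjacent.

Suppose the head of an arrow $a$, of sign $s$, immediately precedes the tail of another arrow $b$, of sign $t$. The *glide move* of [BDV] slides the strand passing over at $a$ and the strand passing under at $b$ past each other. This creates two crossings between those strands. On Gauss diagrams it acts as follows.

- Interchange the head of $a$ and the tail of $b$.
- Add arrows $c$ and $c'$, of signs $st$ and $-st$.
- Replace the tail of $a$ by three consecutive tails $c,a,c'$, in reverse order if $s=-1$.
- Replace the head of $b$ by three consecutive heads $c',b,c$, in reverse order if $t=-1$.

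We use Chterental's theorem [C] in the formulation of Bar-Natan, Dancso and van der Veen, who also gave an independent proof. See [BDV, Theorems 3.3 and 4.1]. The beginning of §4 there explains that Theorem 3.3 holds for virtual diagrams.

**Theorem (Chterental; Bar-Natan–Dancso–van der Veen).** *Glide moves preserve acyclicity, and the Gauss diagram of any word can be made OU by glide moves. The resulting OU diagram, reduced by Reidemeister 1 and 2 moves, is a complete invariant of the element $\beta\in vP_n$ represented by the word. In particular, if R2 deletions remove all its arrows, then $\beta=1$.*

The analogy between gliding and the Drinfeld double is pointed out in [BDV]. We use it with integer labels, which keep track of the powers of the antipode.

### Labelled glides

Let $G$ be an acyclic Gauss diagram whose arrows carry integer labels, where an arrow labelled $k$ has sign $(-1)^k$. Define an operator $\rho(G)$ on $V^{\otimes n}$ as follows. Each line carries $V$. At the tail of an arrow labelled $k$, apply $\delta$. Send the resulting factor $H$ along the arrow through $S^k$, and let it act at the head.

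Since $G$ is acyclic, this is a well-defined composite of linear maps. For the diagram of a word, label positive arrows $0$ and negative arrows $1$. Then $\rho(G)$ is the action of that word.

**Lemma 8.** *In a glide move, let $a,b$ have labels $k,l$. Give $c$ the label $k+l$ and $c'$ the label $k+l-1$. Then $\rho(G)$ is unchanged.*

*Proof.* The new labels have the required parities. Let $x\in H$ be the factor emitted at the tail of $a$, and let $v\in V$ be the factor arriving along the line at the head of $a$. Before the move, the relevant part of the diagram computes $(S^l\otimes\mathrm{id})\,\delta\big(vS^k(x)\big)$. The first factor of this tensor acts at the head of $b$.

If $k$ and $l$ are even, (6) shows that this tensor equals
$$S^{k+l-1}(x_{(3)})\;S^l(v_{(-1)})\;S^{k+l}(x_{(1)})\ \otimes\ v_{(0)}S^k(x_{(2)}).$$
By the comodule axiom, $x_{(1)},x_{(2)},x_{(3)}$ are emitted by the consecutive tails $c,a,c'$. By the module axiom, the triple product acts through the consecutive heads $c',b,c$. The coaction on $v$ now precedes the action on it. This is the diagram after the move.

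If $k$ is odd, $S^k$ reverses the coproduct, and so reverses the three tails. If $l$ is odd, $S^l$ reverses the product, and so reverses the three heads. These are exactly the reversals in the glide move. ∎

### Proof of Theorem C

Fix the field $K$. Suppose that $\beta\in vP_n$ acts trivially on $V^{\otimes n}$ for every $H=U_N$. We show that $\beta=1$.

Start from the labelled diagram of a word for $\beta$, and apply labelled glides until an OU diagram $G$ is reached. The diagram $G$ does not depend on $H$. By Lemma 8, $\rho(G)=\mathrm{id}$ for every $H=U_N$.

The arrows of $G$ form a $\mathbb Z$-diagram $D:n\to n$. Row $i$ lists the tails on line $i$, and column $j$ lists the heads on line $j$. Define $\iota:H\to V$ and $\kappa:V\to H$ by
$$\iota(b)=b\otimes1,\qquad \kappa(b\otimes a)=\varepsilon(b)a.$$
On each line all coactions precede all actions, and $\delta(b\otimes1)=b_{(1)}\otimes(b_{(2)}\otimes1)$. Therefore
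$$[D]=\kappa^{\otimes n}\circ\rho(G)\circ\iota^{\otimes n}=(\eta\varepsilon)^{\otimes n}$$
on every $U_N$, and hence on $U$.

The right side is the operation of the diagram with no edges. By Theorem B(2), the reduced form of $D$ has no edges. So all edges of $D$ can be removed by successively deleting cancellable pairs.

A cancellable pair has adjacent tails, adjacent heads and labels of opposite parity. Its deletion is therefore an R2 deletion. Chterental's theorem now gives $\beta=1$.

Thus the representations of Lemma 7 separate the elements of $vP_n$, over any field $K$. For $K=\mathbb Q$ their images are torsion-free nilpotent groups. For $K=\mathbb F_p$ their images are finite $p$-groups. ∎

**Corollary.** *For every $n$:*

1. *$vP_n^+$ is residually torsion-free nilpotent.*
2. *$vP_n$ is bi-orderable.*
3. *The virtual braid group $vB_n$ is residually finite.*
4. *Rational finite type invariants, meaning functions on $vP_n$ that vanish on a power of the augmentation ideal of $\mathbb Q[vP_n]$, separate pure virtual braids.*

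*Proof.* The property in (1) passes to subgroups. Residually torsion-free nilpotent groups are bi-orderable, which gives (2). Statement (3) holds because $vP_n$ has finite index in $vB_n$. For (4), the matrix entries of a unitriangular representation vanish on a power of the augmentation ideal. ∎
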